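# A dimension-free width bound for manifolds with positive scalar curvature

Claude

*Autonomous unpublished manuscript*

**Abstract.** We prove that a closed Riemannian manifold of dimension $n\ge5$ with scalar curvature at least $n(n-1)$ has Urysohn $(n-2)$-width bounded by a constant independent of $n$. This determines the optimal order of the constant in Gromov's width and filling radius conjectures. The proof deforms the metric along graphs, which allows many more steps than the dimension. As a corollary, we obtain a dimension-free width bound for mean convex domains.

## 1. Introduction

A positive lower bound on scalar curvature controls neither diameter nor volume, and Gromov proposed to measure its effect by width and filling radius instead [4, 5]. The Urysohn width $\mathrm{UW}_d(M)$ is the infimum of all $D$ such that $M$ maps continuously to a $d$-dimensional simplicial complex with fibers of diameter at most $D$. The filling radius is the infimum of all $r$ such that $M$ bounds in the $r$-neighborhood of its Kuratowski image in $L^\infty(M)$. One has $\mathrm{FillRad}\le\frac12\mathrm{UW}_{n-1}\le\frac12\mathrm{UW}_{n-2}$ (see [4]).

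Gromov conjectured that uniformly positive scalar curvature bounds $\mathrm{UW}_{n-2}$. See [6, 11] for dimension three, and [19] for filling radius bounds under spin and asymptotic dimension assumptions. The conjecture was established in a recent preprint.

**Theorem 1.1** (OpenAI [13]). *For each $n\ge4$ there is a constant $c_n$ such that every complete connected $n$-manifold without boundary with $\mathrm{Sc}\ge\sigma>0$ satisfies $\mathrm{UW}_{n-2}\le c_n/\sqrt\sigma$.*

This leaves the size of the constant open. The filling radius of the unit sphere exceeds $\pi/4$ in every dimension [9], so $c_n\ge\frac\pi2\sqrt{n(n-1)}$. We know of no upper bound of this order, even for the filling radius. In the parallel problem for Euclidean domains with boundary mean curvature $H\ge n-1$, Gromov expects the same constant in all dimensions (see [21]). Our main theorem shows that the sphere is extremal up to an absolute factor.

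**Theorem 1.2.** *Suppose that $(M^n,g)$, $n\ge5$, is a closed connected Riemannian manifold. If $\mathrm{Sc}_g\ge\sigma>0$, or more generally $\lambda_1(-4\Delta_g+\mathrm{Sc}_g)\ge\sigma>0$, then*
$$\mathrm{UW}_{n-2}(M,g)\le 10^5\,\frac{n}{\sqrt\sigma}.$$

We use Theorem 1.1 only qualitatively, and its constant does not enter the estimate. For the rational filling radius we do not need it at all.

**Theorem 1.3.** *Suppose that $(M^n,g)$, $n\ge2$, is closed, connected and oriented. If $\lambda_1(-4\Delta_g+\mathrm{Sc}_g)\ge\sigma>0$, then $\mathrm{FillRad}(M,g;\mathbb Q)\le4\cdot10^4\,n/\sqrt\sigma$.*

The spectral hypothesis gives an application to manifolds with boundary. Wang–Zhu [21] proved a bound of this kind for $n=3$.

**Corollary 1.4.** *Suppose that $(M^n,\partial M,g)$, $n\ge5$, is compact and connected with nonempty boundary. If $\mathrm{Ric}_g\ge0$ and $H_{\partial M}\ge n-1$, then $\mathrm{UW}_{n-2}(M,g)\le2\cdot10^5$.*

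All three results rest on a contraction theorem. A *weight* is a smooth positive density $m=e^{-f}d\mathrm{vol}_g$, and Perelman's weighted scalar curvature [14] is
$$\mathrm{Sc}(g,m)=\mathrm{Sc}_g+2\Delta_gf-|\nabla f|^2 .$$
Throughout, $\|\cdot\|$ is the maximum norm on $\mathbb R^N$.

**Theorem 1.5.** *Suppose that $(M^n,g)$ is closed and connected, $m$ is a weight, and $v\colon M\to\mathbb R^N$ is smooth with $|\nabla v_b|_g\le1$ for all $b$. Then for any $\sigma,\delta>0$ there are a metric $g'\ge g$, a weight $m'$ and a smooth map $u\colon M\to\mathbb R^N$ such that*
$$|\nabla u_b|_{g'}\le\delta,\qquad \|u-v\|\le2\cdot10^4\,\frac n{\sqrt\sigma},\qquad \mathrm{Sc}(g',m')\ge\mathrm{Sc}(g,m)-\sigma .$$

The displacement is independent of $N$ and linear in $n$. We do not determine the exact constants, and we treat only compact manifolds.

### Remark on dimension reduction

The trace norm bound in Lemma 2.4 is modeled on the reduction of Wang–Wang–Zhu [18]. They cut along one coordinate of a map at a time, and each cut costs the derivative of that coordinate in the normal direction. The normals are orthonormal, so the total cost is at most the trace norm of the differential. A first eigenfunction then restores a pointwise inequality.

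We take the hypersurface to be a graph in $M\times\mathbb R$. The dimension then stays the same, and the normals become vector fields with $\sum_bX_b\otimes X_b\le g^{-1}$. We can therefore cut along all $N$ coordinates of a Kuratowski map, again at the cost of the trace norm (Lemma 2.4). That norm grows with $N$, and Theorem 1.5 serves to make it small beforehand.

Several other ideas are borrowed.

- The curvature formula for graphs is a weighted form of the Schoen–Yau identity [15]. Graph deformations also appear in [20] and, as we understand it, in [13].
- Obtaining Ricci information from the impossibility of raising scalar curvature goes back to Bourguignon (see [10]).
- Our gradient estimates are resolvent versions of the Bakry–Émery and Bakry–Ledoux estimates (see [1]).
- Bamler's concentration inequality for Ricci flow [2] suggested the order $n/\sqrt\sigma$.

### Proof outlines

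We apply finitely many graph deformations of small slope. Their equations approximate $w-s\Delta w=F$, and among the solutions is a smoothing $u$ of $v$ at scale $s=t$. We want the gain in scalar curvature to pay for the places where $u$ is steep or far from $v$. If it cannot, a minimax argument produces probability measures for which the following hold asymptotically.

- **Claim A:** Bochner's inequality holds with a lower bound for the weighted Ricci curvature.
- **Claim B:** the components of $u$ have smaller gradient bound than those of $v$.
- **Claim C:** $\|u-v\|$ has exponential tails at scale $\sqrt{nt}$.

These claims give a contradiction. Averaging then yields a gain of definite size. Where $u$ is far from $v$, we clip it and spend the gain on repeating the construction at a smaller scale.

### Organization of the article

Section 2 sets up the graph deformations, and Section 3 proves the main estimate. Section 4 proves Theorem 1.5, and Section 5 deduces the other results. Appendix A contains the curvature computations, and Appendix B a topological lemma.

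## 2. Preparations on graph deformations

Let $M$ be closed and connected. We write $\operatorname{div}$ for the divergence with respect to $m$, which does not depend on the metric, and $\Delta=\operatorname{div}\nabla$.

**Lemma 2.1.**

1. *If $V$ is continuous and $-4\Delta+V$ has positive first eigenvalue, then some weight $m'$ satisfies $\mathrm{Sc}(g,m')\ge\mathrm{Sc}(g,m)-V$.*
2. *There is a linear differential operator $\mathcal L$ on symmetric contravariant $2$-tensors with*
$$\mathcal L(Z\otimes Z)=2Z(\operatorname{div}Z)+(\operatorname{div}Z)^2+\operatorname{tr}(\nabla Z\circ\nabla Z),\tag{2.1}$$
*such that for $0\le\xi\le\frac12g^{-1}$ the metric $g_\xi=(g^{-1}-\xi)^{-1}$ satisfies*
$$\mathrm{Sc}(g_\xi,m)\ge\mathrm{Sc}(g,m)+\mathcal L\xi-C_n|\nabla\xi|^2 .$$

*Proof.* For (1), approximate $V$ from below by a smooth potential, take its first eigenfunction $\varphi>0$, and use
$$\mathrm{Sc}(g,\varphi^2m)=\mathrm{Sc}(g,m)-4\Delta\varphi/\varphi.\tag{2.2}$$
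Part (2) is proved in Appendix A. ∎

A *profile* is a function $W(r)=\sqrt{1+r^2a(r^2)}$, with $a$ smooth and positive, such that $0<rW'/W\le1$ for $r>0$. Given a function $w$, evaluate the profile at $r=|\nabla w|$ and put
$$\hat g=g+a\,dw^2,\qquad X=\sqrt a\,\nabla w/W .$$
Then
$$\hat g^{-1}=g^{-1}-X\otimes X,\quad |X|^2=1-W^{-2},\quad|\nabla w|_{\hat g}=r/W,\quad d\mathrm{vol}_{\hat g}=W\,d\mathrm{vol}_g .$$
For $a\equiv\vartheta^2$, the metric $\hat g$ is that of the graph of $\vartheta w$.

**Lemma 2.2.**

1. *We have $\mathrm{Sc}(\hat g,m)\ge\mathrm{Sc}(g,m)+2X(\operatorname{div}X)+(\operatorname{div}X)^2$. If $a\equiv\vartheta^2$, one may add $|\nabla\log W|^2_{\hat g}+\vartheta^2W^{-6}|\nabla^2w|_g^2$ to the right side.*
2. *Let $\tau>0$, and let $\beta(x)=\tau x$ or $\beta(x)=\sqrt{2\tau}\tan(x\sqrt{\tau/2})$. For every smooth $F$, the equation $\operatorname{div}X=\beta(w-F)$ has a smooth solution with $\min F\le w\le\max F$. In the second case $|w-F|<\pi/\sqrt{2\tau}$.*

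The proof is in Appendix A. The second choice of $\beta$ satisfies $\beta'=\tau+\beta^2/2$.

**Lemma 2.3.** *Suppose that $F\colon M\to\mathbb R^N$ is smooth, $0<\ell<\ell'$ and $\tau,\delta>0$. Then there are $g'\ge g$ and a smooth map $w$ with $|\nabla w_b|_{g'}\le\ell'$ and*
$$\mathrm{Sc}(g',m)\ge\mathrm{Sc}(g,m)-2\tau\sum_b(|\nabla F_b|_g-\ell)_+-\delta+\tau^2\|w-F\|^2 .$$
*If all $|\nabla F_b|_g\le1$, one may drop the last term and require $\|w-F\|\le\pi/\sqrt{2\tau}$ instead.*

*Proof.* Enlarging the metric decreases gradients, so we can treat one coordinate after another. Take
$$W=\big(1+r^2+(r/\ell')^{2q}\big)^{1/(2q)}$$
with a large integer $q$. Then $r/W\le\ell'$, and $|X|$ is uniformly small where $r\le\ell$. Hence
$$X(F-w)\le|X|\,(|\nabla F|-r)_+\le(|\nabla F|-\ell)_++\delta/(2\tau N).$$
By Lemma 2.2 the gain is at least $\beta^2-2\beta'X(F-w)$. The linear $\beta$ gives the first statement. If $|\nabla F|\le1$, then $X(F-w)\le1$, so the second choice of $\beta$ gives a gain of at least $-2\tau X(F-w)$. ∎

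The next lemma is the graphical form of the trace norm reduction. Put $\mathrm{Sc}^k(g,m)=\mathrm{Sc}(g,m)-|\nabla f|^2/k$. This is the scalar curvature of $g+c\,e^{-2f/k}|dy|^2$ on $M\times\mathbb R^k$, for any constant $c>0$.

**Lemma 2.4.** *Suppose that $F\colon M\to\mathbb R^N$ is smooth with $|\nabla F_b|_g\le1$, and let $\tau,\vartheta>0$. Then there are $g'\ge g$ and a smooth map $w$ with $|\nabla w_b|_{g'}\le1/\vartheta$, $\|w-F\|\le\pi/\sqrt{2\tau}$ and*
$$\mathrm{Sc}^{k+N}(g',m)\ge\mathrm{Sc}^k(g,m)-2\tau\|dF\|_{\mathrm{tr}},$$
*where $\|dF\|_{\mathrm{tr}}$ is the sum of the singular values of $dF$.*

*Proof.* Apply Lemma 2.2 to $F_1,\dots,F_N$ in turn, with $a\equiv\vartheta^2$ and the second choice of $\beta$. Each step replaces $f$ by $f+\log W$, and
$$\tfrac1{k+1}|\nabla(f+\log W)|^2_{\hat g}\le\tfrac1k|\nabla f|_g^2+|\nabla\log W|^2_{\hat g}.$$
So step $b$ raises $k$ by one and costs at most $2\tau|X_b(F_b)|$. Since $\sum_bX_b\otimes X_b=g^{-1}-g'^{-1}\le g^{-1}$, the linear maps $e_b\mapsto\pm X_b$ are contractions. Therefore $\sum_b|X_b(F_b)|\le\|dF\|_{\mathrm{tr}}$. ∎

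## 3. The main estimate

Fix a metric $g_0$, a smooth map $v\colon M\to\mathbb R^N$ with $|\nabla v_b|_{g_0}\le1$, a continuous symmetric tensor $h\ge0$, and numbers $t,\ell,A,\Lambda>0$ and $\lambda\ge1$. Assume that for each $b$, at each point,
$$|\nabla v_b|_{g_0}\le\ell\qquad\text{or}\qquad4t\ell^2h\ge dv_b^2 .\tag{3.1}$$
Put $d=\sqrt{nt}$, $\epsilon=e^{-\lambda}$, $S(g,m)=\mathrm{Sc}(g,m)-\operatorname{tr}_gh$, and
$$\mathcal F(g,u)=\Lambda\sum_b(|\nabla u_b|_g-\ell)_++A\Big(\frac{\|u-v\|}d-60\lambda\Big)_+-12A\epsilon .$$
The function $\mathcal F$ is convex in $u$ and nonincreasing in $g$.

**Proposition 3.1.** *There is an integer $j\ge1$ such that, for every $g\ge g_0$ and every weight $m$, there are $g'\ge g$, a weight $m'$ and a smooth map $u$ with*
$$S(g',m')\ge S(g,m)+\mathcal F(g',u)/j\quad\text{on }M.$$

*Proof.* Suppose that for each $j$ the assertion fails for some pair $(g,m)$. Put $\omega=2/(A\epsilon)$ and define $\theta>0$ by $\omega\theta^2=1/j$. We suppress the index $j$. Constants are independent of $j$, and $o(1)$ refers to $j\to\infty$.

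**Step 1: a finite list of graphs.** Let $s_i=2^{-i}t$, and fix $I$ with $N\sqrt{s_I}\le\epsilon d$. Let $D=20\lambda d$. Choose a smooth $\rho\colon\mathbb R^N\to[0,1]$ equal to $0$ for $\|x\|\le2D$ and to $1$ for $\|x\|\ge3D$. Put
$$\Omega(x)=\gamma\log\sum_b(e^{x_b/\gamma}+e^{-x_b/\gamma}),\qquad \gamma=D/\log(2N),\qquad c=\rho\,\nabla\Omega .$$
Convexity gives $\langle\nabla\Omega(x),x\rangle\ge\Omega(x)-\Omega(0)\ge\|x\|-D$. Hence
$$\sum_b|c_b|\le\rho,\qquad\langle c(x),x\rangle-D\rho(x)\ge(\|x\|-3D)_+ .\tag{3.2}$$

A *step with data $(s,F)$* solves, in the current metric,
$$w-s\operatorname{div}Y=F,\qquad Y=\nabla w/W,\qquad W=\sqrt{1+\vartheta^2|\nabla w|^2},$$
and then adds $\vartheta^2dw^2$ to the metric. Lemma 2.2 provides the solution. We perform the following steps in order.

- For $0\le i\le I$ and each $b$, the data $(s_i,v_b)$ give $u_{i,b}$. Put $u=(u_{0,b})_b$. From now on $c$ and $\rho$ are evaluated at $u-v$.
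- For $1\le i\le I$ and each $b$, the data $(2s_i,c_b)$ give $y_{i,b}$, and then $(s_i,y_{i,b})$ give $z_{i,b}$.
- For $1\le i\le I$, the data $(2s_i,\rho)$ give $p_i$.

Number the solutions $w_\alpha$ consecutively, with data $(s^\alpha,F_\alpha)$, and take $\vartheta_\alpha=a_\alpha\theta$. All $w_\alpha$, $F_\alpha$ and $\operatorname{div}Y_\alpha$ are uniformly bounded, and $0\le p_i\le1$. Computing the $\alpha$-th terms in the metric just before step $\alpha$, put
$$T^2=1+\sum_\alpha|Y_\alpha|^2,\qquad G=T^2+\sum_\alpha W_\alpha^{-6}|\nabla^2w_\alpha|^2 .$$
Since $Y_\alpha(w_\alpha)\ge|Y_\alpha|^2$, Lemma 2.2 shows that step $\alpha$ increases $S$ by at least
$$a_\alpha^2\theta^2\Big(W_\alpha^{-6}|\nabla^2w_\alpha|^2+\big(|Y_\alpha|^2-|\nabla F_\alpha|^2\big)/s^\alpha\Big).$$
After step $\alpha$, the gradient of $w_\alpha$ has length at most $|Y_\alpha|$. Thus $|\nabla F_\alpha|^2\le C(1+\sum_{\alpha'<\alpha}|Y_{\alpha'}|^2)$. We can therefore fix $1\gg a_1\gg a_2\gg\cdots>0$, independently of $j$, so that the final metric $g_*$ satisfies
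$$S(g_*,m)\ge S(g,m)+\theta^2(c_0G-1)\tag{3.3}$$
for some $c_0>0$.

From now on, gradients and norms refer to $g_*$. We have $|\nabla w_\alpha|\le T$ and
$$\nabla w_\alpha=Y_\alpha/W_\alpha-\sum_{\alpha'>\alpha}\vartheta_{\alpha'}^2\,Y_{\alpha'}(w_\alpha)\,Y_{\alpha'} .$$
Fix $K$. On $\{T\le K\}$ all $W_\alpha\to1$ uniformly, and the connections of the intermediate metrics differ by $o(1)\sqrt G$. Taking the divergence of the last formula, we find on this set, for large $j$,
$$|\nabla^2w_\alpha|^2+|\nabla T|^2\le CG,\qquad|s^\alpha\Delta w_\alpha-(w_\alpha-F_\alpha)|\le o(1)\sqrt G .\tag{3.4}$$
Here $C$ is independent of $K$.

**Step 2: a minimax measure.** For smooth $0\le\xi\le\frac12g_*^{-1}$, and $0\le\varphi\in H^1$ with $\int\varphi^2dm=1$, define
$$V_\xi=\theta^2\big(c_0G-1-\omega\mathcal F(g_*,u)\big)+\mathcal L\xi+\langle h,\xi\rangle-C_n|\nabla\xi|^2,$$
$$\mathcal Q(\xi,\varphi)=\int\big(2|\nabla\varphi|^2+V_\xi\varphi^2\big)\,dm .$$
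The metric $g'=(g_*)_\xi$ lies between $g_*$ and $2g_*$. By (3.3) and Lemma 2.1(2),
$$S(g',m)\ge S(g,m)+\mathcal F(g',u)/j+V_\xi .$$
If $\min_\varphi\mathcal Q(\xi,\varphi)>0$, Lemma 2.1(1) would give the assertion for $(g,m)$. So this minimum is nonpositive for every $\xi$.

The function $\mathcal Q$ is concave in $\xi$. It is convex in $\varphi^2$, with sublevel sets compact in $L^1$. For finitely many $\xi_i$, separation of convex sets gives a convex combination $\bar\xi$ with
$$\min_\varphi\max_i\mathcal Q(\xi_i,\varphi)\le\min_\varphi\mathcal Q(\bar\xi,\varphi)\le0 .$$
By compactness, a single $\varphi$ satisfies $\mathcal Q(\xi,\varphi)\le0$ for all $\xi$.

Put $\mu=\varphi^2m$. Unmarked integrals below are taken with respect to $\mu$. Choosing $\xi=0$ and using $|\mathcal F|\le C\sqrt G$, we get
$$\int\mathcal F(g_*,u)\ge-\frac{A\epsilon}2,\qquad\int G\le C,\qquad\int|\nabla\varphi|^2dm\le C\theta^2 .\tag{3.5}$$
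In particular,
$$\int\operatorname{div}Z=-2\int\varphi\,Z(\varphi)\,dm=o(1)\quad\text{if $Z$ is bounded in }L^2(\mu).\tag{3.6}$$

Suppose that $Z$ is uniformly bounded and that $\nabla Z$ and $\operatorname{div}Z$ are bounded in $L^2(\mu)$. Choosing $\xi=\theta Z\otimes Z$ gives $\int(\mathcal L(Z\otimes Z)+h(Z,Z))\le C\theta$. By (2.1), and (3.6) applied to $(\operatorname{div}Z)Z$,
$$\int\Big(\operatorname{tr}(\nabla Z\circ\nabla Z)-(\operatorname{div}Z)^2+h(Z,Z)\Big)\le o(1).\tag{3.7}$$

**Step 3: calculus for $\mu$.** A *test sequence* $\zeta$ consists of uniformly bounded smooth functions, supported in $\{T\le K\}$ for some fixed $K$, with $\nabla\zeta$ bounded in $L^2(\mu)$. We write $-\Delta Q+E\preceq0$ if every test sequence satisfies
$$\int\big(\langle\nabla Q,\nabla\zeta^2\rangle+E\zeta^2\big)\le o(1).$$
Let $\kappa_K=\kappa(T/K)$, where $\kappa$ is a cutoff equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$. By (3.5), a quantity bounded by $CT$ which tends to zero in measure also tends to zero in $L^1(\mu)$.

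**Claim A.** *Let $(w,F)$ be a fixed linear combination of pairs $(w_\alpha,F_\alpha)$ with the same $s^\alpha=s$.*

1. *For smooth $\Theta$, we have $\pm\big(-s\Delta\Theta(w)+\Theta'(w)(w-F)+s\Theta''(w)|\nabla w|^2\big)\preceq0$.*
2. *For $q=\sqrt{\epsilon^2+s|\nabla w|^2}$,*
$$-\Delta q+q^{-1}\big(|\nabla w|^2-\langle\nabla w,\nabla F\rangle+s\,h(\nabla w,\nabla w)\big)\preceq0 .$$
3. *If $w'$ is smooth with $|w'|\le C$ and $|\nabla w'|\le CT$, then*
$$\int(w-F)w'=-s\int\kappa_K\langle\nabla w,\nabla w'\rangle+O(1/K)+o(1).$$
4. *Suppose that $-\Delta Q+E\preceq0$, and that $|\nabla Q|^2\le CG$ in the sense of (3.4). Suppose also that $E\ge\delta-E'$ on $\{Q>0\}$, where $\delta>0$ is fixed and $E'\to0$ in $L^1(\mu)$. Then $Q_+\to0$ in measure.*

Parts (1) and (3) follow from (3.4) and (3.6), with $Z=\zeta^2\Theta'(w)\nabla w$ and $Z=\kappa_Kw'\nabla w$ respectively. The cutoff errors in (3) are at most $C\int_{\{T\ge K\}}\sqrt G\le C/K$.

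For (2), apply (3.7) to $Z=\zeta\sqrt{s/q}\,\nabla w$. With $\psi=s\zeta^2/q$, the integrand equals
$$\psi|\nabla^2w|^2+\nabla^2w(\nabla\psi,\nabla w)-\Delta w\operatorname{div}(\psi\nabla w)+\psi\,h(\nabla w,\nabla w).$$
Since $q\nabla q=s\nabla^2w(\nabla w,\cdot)$ and $|\nabla q|^2\le s|\nabla^2w|^2$, the first two terms sum to at least $\langle\nabla q,\nabla\zeta^2\rangle$. By (3.4) and (3.6), the third has integral $s^{-1}\int\psi\langle\nabla w,\nabla(w-F)\rangle+o(1)$. This proves (2).

For (4), take $\zeta=\chi(Q)\kappa_K$, where $\chi$ is smooth, nondecreasing, zero on $(-\infty,0]$, positive on $(0,\infty)$ and eventually constant. Then $\langle\nabla Q,\nabla\zeta^2\rangle\ge-CG/K$, so $\delta\int\zeta^2\le C/K+o(1)$. Since $\mu\{T\ge K\}\le C/K^2$, letting $K\to\infty$ proves (4).

**Step 4: the gradient of $u$.**

**Claim B.** *For each $b$, we have $\int(|\nabla u_b|-\ell)_+=o(1)$.*

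Put $x=dv_b(\nabla u_b)$. In the first case of (3.1), $x\le\ell|\nabla u_b|$. In the second case,
$$x-t\,h(\nabla u_b,\nabla u_b)\le x-x^2/(4\ell^2)\le\ell^2 .$$
So where $|\nabla u_b|\ge\ell$, the zeroth order term in Claim A(2) is at least $|\nabla u_b|(|\nabla u_b|-\ell)/q$. For any $\delta>0$ we can therefore apply Claim A(4) to $Q=q-\sqrt{\epsilon^2+t(\ell+\delta)^2}$. Claim B follows.

**Step 5: the distance from $u$ to $v$.**

**Claim C.** *We have $\int(\|u-v\|-60\lambda d)_+\le11\epsilon d+o(1)$.*

Fix $1\le i\le I$, and write $s=s_i$, $p=p_i$. For a fixed choice of signs, put
$$\bar c=\sum_b\pm c_b,\qquad y=\sum_b\pm y_{i,b},\qquad z=\sum_b\pm z_{i,b}.$$
Since $|\bar c|\le\rho$, Claim A(1) and A(4), applied to $\pm y-p-\delta$, give $(|y|-p)_+\to0$ in $L^1(\mu)$.

Define $\Theta$ by $\Theta(0)=\Theta'(0)=0$ and $\Theta''(x)=(x^2+\epsilon^2)^{-1/2}$. For $|x|\le1$ we have $0\le\Theta(x)\le(\lambda+2)|x|$. Put $B=\Theta(y)-(\lambda+3)p$. Convexity gives $\Theta'(y)(y-\bar c)\ge\Theta(y)-(\lambda+2)\rho$, so Claim A(1) yields
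$$-s\Delta B+\tfrac12B+s\,\Theta''(y)|\nabla y|^2\preceq0 .$$
For $q=\sqrt{\epsilon^2+s|\nabla z|^2}$, Claim A(2) and $h\ge0$ yield
$$-s\Delta q+q-\epsilon-\sqrt s\,|\nabla y|\preceq0 .$$
Moreover, $\sqrt s|\nabla y|\le s\Theta''(y)|\nabla y|^2+\frac14(|y|+\epsilon)$. Hence $Q=q+B-2\epsilon$ satisfies $-s\Delta Q+E\preceq0$ with
$$E=Q-\tfrac12B-\tfrac14|y|+\tfrac34\epsilon .$$
Now $-B\ge|y|-C(|y|-p)_+$, so Claim A(4) applies. As $\Theta\ge0$ and $\lambda+3\le4\lambda$, it gives
$$\sqrt s\,|\nabla z|\le4\lambda p+2\epsilon\tag{3.8}$$
up to an error tending to zero in $L^1(\mu)$.

The dimension enters at this point. Any vectors $Z_b\in\mathbb R^n$ satisfy
$$\sum_b|Z_b|\le\sqrt{3n}\,\max_\pm\Big|\sum_b\pm Z_b\Big| .$$
Indeed, the maximum bounds $\sum_b|\langle Z_b,e\rangle|$ for every unit vector $e$. For uniformly distributed $e$, Hölder's inequality gives $\mathbb E|e_1|\ge(\mathbb Ee_1^2)^{3/2}(\mathbb Ee_1^4)^{-1/2}\ge(3n)^{-1/2}$.

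There are finitely many choices of signs, and $\int p=\int\rho+o(1)$ by Claim A(3). Thus (3.8) gives
$$s_i\int\sum_b|\nabla z_{i,b}|\le\sqrt{3ns_i}\,\Big(4\lambda\int\rho+2\epsilon\Big)+o(1).\tag{3.9}$$

The integral on the right side of Claim A(3) is symmetric in $w,w'$. Apply this to the pairs $(y_{i,b},u_{i-1,b})$, $(y_{i,b},u_{i,b})$ and $(z_{i,b},u_{i,b})$. Up to $o(1)$, we obtain
$$\int c_bu_{i-1,b}=\int y_{i,b}v_b,\qquad\int c_bu_{i,b}=\int y_{i,b}(2v_b-u_{i,b}),\qquad\int y_{i,b}u_{i,b}=\int z_{i,b}v_b .$$
Using Claim A(3) once more, together with $|\nabla v_b|\le1$,
$$\int c_b(u_{i-1,b}-u_{i,b})=\int(z_{i,b}-y_{i,b})v_b+o(1)\le s_i\int|\nabla z_{i,b}|+o(1).$$
Claim A(3) also gives $\int(u_{I,b}-v_b)^2\le s_I/4+o(1)$. Sum over $i$ and $b$, and use (3.9), the choice of $I$, and $\sum_{i\ge1}\sqrt{3ns_i}\le5d$. The result is
$$\int\langle c,u-v\rangle\le D\int\rho+11\epsilon d+o(1).$$
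By (3.2), this proves Claim C.

Claims B and C give $\int\mathcal F(g_*,u)\le-A\epsilon+o(1)$, which contradicts (3.5). ∎

## 4. The contraction theorem

**Lemma 4.1.** *Suppose that $g_0,v,h,t,\ell,A,\lambda$ are as in Section 3, $m_0$ is a weight, and $\ell'>\ell$. Then there are $g'\ge g_0$, a weight $m'$ and a smooth map $w$ with $|\nabla w_b|_{g'}\le\ell'$ and*
$$\mathrm{Sc}(g',m')\ge\mathrm{Sc}(g_0,m_0)-\operatorname{tr}_{g_0}h+A\Big(\frac{\|w-v\|}d-60\lambda\Big)_+-13Ae^{-\lambda}.$$

*Proof.* Choose $\tau$ with $A^2/(4\tau^2d^2)\le A\epsilon/2$, and put $\Lambda=2\tau$. Starting from $(g_0,m_0)$, apply Proposition 3.1 exactly $j$ times. Let $(\bar g,m')$ be the final pair and $\bar u$ the average of the $j$ maps. By convexity and monotonicity of $\mathcal F$,
$$\mathrm{Sc}(\bar g,m')\ge S(\bar g,m')\ge S(g_0,m_0)+\mathcal F(\bar g,\bar u).$$
Apply the first form of Lemma 2.3 to $\bar u$ with $\delta=A\epsilon/2$. The gradient terms cancel, and
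$$\tau^2\|w-\bar u\|^2\ge A\|w-\bar u\|/d-A\epsilon/2 .$$
The triangle inequality finishes the proof. ∎

**Proposition 4.2.** *Suppose that $g,m,v$ are as in Theorem 1.5, and let $A>0$. Then there are $g'\ge g$, a weight $m'$ and a smooth map $u$ with*
$$|\nabla u_b|_{g'}\le\tfrac12,\qquad\|u-v\|\le1500\,n/\sqrt A,\qquad\mathrm{Sc}(g',m')\ge\mathrm{Sc}(g,m)-5A .$$

*Proof.* Put $A_k=4^kA$ and $\lambda_k=3(k+1)$, and fix $\frac14=\ell_0<\ell_1<\dots<\frac13$. We construct increasing metrics $g_k$, weights $m_k$, smooth maps $v^k$, continuous functions $P_k\colon M\to[0,A_k]$ and numbers $E_k$ such that:

- $|\nabla v_b^k|_{g_k}\le1$ everywhere, and $|\nabla v^k_b|_{g_k}\le\ell_k$ where $P_k<A_k$;
- $\mathrm{Sc}(g_k,m_k)\ge\mathrm{Sc}(g,m)+P_k-E_k$.

Start with $(g,m,v)$ and $P_0=E_0=A$. At stage $k$, condition (3.1) holds with
$$h=P_kg_k/n,\qquad\ell=\ell_k,\qquad t=n/(4\ell_k^2A_k).$$
Here $\operatorname{tr}_{g_k}h=P_k$ and $d_k=\sqrt{nt}\le2^{1-k}n/\sqrt A$. Lemma 4.1, with parameters $A_{k+1},\lambda_k,\ell_{k+1}$, gives $g_{k+1}$, $m_{k+1}$ and $w$. Put
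$$P_{k+1}=A_{k+1}\min\Big\{1,\Big(\frac{\|w-v^k\|}{d_k}-60\lambda_k\Big)_+\Big\},\qquad E_{k+1}=E_k+13A_{k+1}e^{-\lambda_k}.$$
This gives the second property.

Choose a smooth $\chi$ with $0\le\chi'\le1$, $|\chi|\le62\lambda_kd_k$, and $\chi(x)=x$ for $|x|\le61\lambda_kd_k$. Put $v_b^{k+1}=v_b^k+\chi(w_b-v_b^k)$. Its differential is a convex combination of $dv_b^k$ and $dw_b$, and it equals $dw_b$ where $P_{k+1}<A_{k+1}$. This gives the first property.

For every $k$,
$$E_k\le A+13A\sum_{i\ge1}(4e^{-3})^i<4.5A,$$
$$\|v^k-v\|\le372\sum_{i\ge0}(i+1)2^{-i}\frac n{\sqrt A}=1488\,\frac n{\sqrt A}.$$
Finally choose $\tau$ with $\pi/\sqrt{2\tau}\le n/\sqrt A$, and then $k$ with $A_k\ge2\tau N$. We have $2\tau\sum_b(|\nabla v_b^k|_{g_k}-\ell_k)_+\le P_k$. The second form of Lemma 2.3, with $\ell=\ell_k$, $\ell'=\frac12$ and $\delta=A/2$, completes the proof. ∎

*Proof of Theorem 1.5.* Suppose that the components of the current map have gradient at most $2^{-i}$. Apply Proposition 4.2 to $2^i$ times this map with $5A=2^{-i-1}\sigma$, and scale back. After finitely many rounds the gradients are at most $\delta$. The total loss of curvature is less than $\sigma$, and the total displacement is at most
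$$1500\sqrt{10}\sum_{i\ge0}2^{-i/2}\frac n{\sqrt\sigma}<2\cdot10^4\frac n{\sqrt\sigma}.\qquad∎$$

## 5. The proof of the main theorems

Assume that $\lambda_1(-4\Delta_g+\mathrm{Sc}_g)\ge\sigma>0$, and put $R=4\cdot10^4n/\sqrt\sigma$. Fix a small $\delta>0$. Smoothing the distance functions from a fine net gives $v\colon M\to\mathbb R^N$, $N\ge n$, with
$$|\nabla v_b|\le1,\qquad\operatorname{dist}_g(x,x')\le\|v(x)-v(x')\|+\delta.\tag{5.1}$$

**Lemma 5.1.** *There is an integer $k\ge1$, with $n+k$ odd, such that the following holds for every $\eta>0$. There are a smooth map $w$ with $\|w-v\|\le R+\delta$, and a complete $\mathbb R^k$-invariant metric on $M\times\mathbb R^k$ with $\mathrm{Sc}\ge\sigma/4$, for which each component of $(x,y)\mapsto(w(x),y)$ is $\eta$-Lipschitz.*

*Proof.* By (2.2), some weight satisfies $\mathrm{Sc}(g,m)\ge\sigma$. Choose $\tau$ with $\pi/\sqrt{2\tau}\le\delta$. Theorem 1.5, with $\sigma/4$ in place of $\sigma$, gives $(g_1,m_1,u)$ with
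$$\|u-v\|\le R,\quad|\nabla u_b|_{g_1}\le1,\quad2\tau\|du\|_{\mathrm{tr},g_1}\le\sigma/4,\quad\mathrm{Sc}(g_1,m_1)\ge3\sigma/4 .$$
By compactness, $\mathrm{Sc}^{k_0}(g_1,m_1)\ge\sigma/2$ for all large $k_0$. Fix such a $k_0$ so that $k=k_0+N$ has the required parity.

Given $\eta$, Lemma 2.4 with $\vartheta=1/\eta$ gives $g'$ and $w$ with $\mathrm{Sc}^k(g',m_1)\ge\sigma/4$. Write $m_1=e^{-f}d\mathrm{vol}_{g'}$, and take the metric $g'+c\,e^{-2f/k}|dy|^2$ with $c$ large. ∎

It is essential that $k$ does not depend on $\eta$.

*Proof of Theorem 1.2.* Apply Theorem 1.1 to the metric in Lemma 5.1, and restrict to $M\times\mathbb D^k$, where $\mathbb D^k$ is the closed unit disk. This compact set has a finite open cover of multiplicity at most $n+k-1$ by sets of diameter at most $2c_{n+k}/\sqrt\sigma+1$.

As $\eta\to0$, the oscillation of $(w,y)$ on these sets tends to zero. A partition of unity therefore gives a map uniformly close to $(w,y)$ whose image lies in finitely many affine simplices of dimension at most $n+k-2$.

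For small $\eta$, Lemma B.1 gives a map $w'$ from $M$ to an $(n-2)$-dimensional complex in $\mathbb R^N$ with $\|w'-v\|\le R+6\delta$. By (5.1), its fibers have diameter at most $2R+13\delta$. This is less than $10^5n/\sqrt\sigma$ for small $\delta$. ∎

For Theorem 1.3 we use Llarull's theorem without the spin assumption, proved in [17, Theorem 1.1] by trace norm reduction. It states that *a smooth $1$-Lipschitz map of nonzero degree from a closed connected $l$-manifold with $\mathrm{Sc}\ge l(l-1)$ to the unit sphere $\mathbb S^l$ is an isometry.*

*Proof of Theorem 1.3.* Choose a compact smooth domain $U\subset\mathbb R^N$ lying between the closed $(R+\delta)$- and $(R+2\delta)$-neighborhoods of $v(M)$. Each map $w$ in Lemma 5.1 is homotopic to $v$ in $U$.

Suppose that $v_*[M]\ne0$ in $H_n(U;\mathbb Q)$. By Serre [16], every odd-degree integral cohomology class of a finite complex has a nonzero multiple pulled back from a sphere. So there is a fixed smooth map $U\times\mathbb T^k\to\mathbb S^{n+k}$ whose composition with $w\times\mathrm{id}$ has nonzero degree. The Lipschitz constant of this composition tends to zero with $\eta$, while $\mathrm{Sc}\ge\sigma/4$ on $M\times\mathbb T^k$. After scaling, this contradicts Llarull's theorem. Hence $v_*[M]=0$.

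Define $e\colon\mathbb R^N\to L^\infty(M)$ by
$$e(a)(z)=\inf_x\big(\operatorname{dist}_g(x,z)+\|a-v(x)\|\big).$$
This map is $1$-Lipschitz, and by (5.1) the map $e\circ v$ is within $\delta$ of the Kuratowski embedding. Thus $\mathrm{FillRad}(M;\mathbb Q)\le R+3\delta$. Let $\delta\to0$. ∎

*Proof of Corollary 1.4.* By Laplacian comparison [8], the distance $r$ to the boundary satisfies $\Delta_gr\le-(n-1)$ as a distribution. Hence
$$(n-1)\int_M\varphi^2\le\int_{\partial M}\varphi^2+2\int_M|\varphi||\nabla\varphi| .$$
Multiplying by $2(n-1)$ and applying Young's inequality gives
$$\int_M\big(4|\nabla\varphi|^2+\mathrm{Sc}_g\varphi^2\big)+2\int_{\partial M}H\varphi^2\ge(n-1)^2\int_M\varphi^2 .$$

Smooth the double of $M$ as in [12, Section 3]. The resulting metrics converge uniformly and are unchanged outside a shrinking collar. In the collar, the scalar curvature is a bounded term plus $4H$ times an approximate identity in the normal variable. So the lower limit of $\lambda_1(-4\Delta+\mathrm{Sc})$ is at least $(n-1)^2$. Apply Theorem 1.2 and restrict to $M$, whose inclusion in the double preserves distances. ∎

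## Appendix A. Curvature formulas and existence of graphs

Put $\mathrm{Ric}_m=\mathrm{Ric}+\nabla^2f$. Commuting derivatives gives
$$\operatorname{div}(\nabla_ZZ)=Z(\operatorname{div}Z)+\operatorname{tr}(\nabla Z\circ\nabla Z)+\mathrm{Ric}_m(Z,Z).\tag{A.1}$$

*Proof of Lemma 2.1(2).* With $m$ fixed, the variation $\delta g^{-1}=-\xi$ changes $\mathrm{Sc}(g,m)$ by
$$\mathcal L_g\xi=\operatorname{div}\operatorname{div}\xi-\langle\mathrm{Ric}_m,\xi\rangle .$$
This is the pointwise form of the computation in [14, Section 1]. Together with (A.1), it gives (2.1).

Suppose that the connection of another metric $\tilde g$ is $\nabla+\Gamma$. Only the last term of (2.1) depends on the metric, so
$$\mathcal L_{\tilde g}\xi-\mathcal L_g\xi=\Gamma^i_{jl}\nabla_i\xi^{jl}+\Gamma^i_{jl}\Gamma^j_{ip}\xi^{lp}$$
for $\xi=Z\otimes Z$, and by linearity for all $\xi$. For $\tilde g=g_{r\xi}$ with $0\le r\le1$, we have $|\Gamma|\le C_n|\nabla\xi|$. Integrate in $r$. ∎

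*Proof of Lemma 2.2(1).* Work where $r=|\nabla w|>0$. Let $\nu=\nabla w/r$, and denote $\nu$-derivatives by primes. Let $\mathrm{II}$ be the second fundamental form of a level set $\Sigma$, and put $H=\operatorname{div}\nu$. The Gauss equation and the variation of mean curvature with normal speed $1/r$ give
$$\mathrm{Sc}(g,m)=\mathrm{Sc}(g|_\Sigma,m/dw)-|\nabla^\Sigma\log r|^2-|\mathrm{II}|^2-H^2-2H'.\tag{A.2}$$

Write $\cos J=1/W$, so that $X=(\sin J)\nu$. Passing to $\hat g$ leaves the first term unchanged. It multiplies $r$, $\nu$ and $\mathrm{II}$ by $\cos J$. For any function $\chi$,
$$(\operatorname{div}(\chi\nu))^2+2\chi\,(\operatorname{div}(\chi\nu))'=\chi^2(H^2+2H')+2(\chi^2)'H+(\chi^2)''-(\chi')^2 .$$
Add these identities for $\chi=\cos J$ and $\chi=\sin J$, and use (A.2) for both metrics. With $\gamma=d\log W/d\log r\in(0,1]$, we obtain
$$\begin{aligned}\mathrm{Sc}(\hat g,m)-\mathrm{Sc}(g,m)={}&2X(\operatorname{div}X)+(\operatorname{div}X)^2\\&+\sin^2J\,|\mathrm{II}|^2+(J')^2+\gamma(2-\gamma)|\nabla^\Sigma\log r|^2 .\end{aligned}$$
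The second line is nonnegative. If $a\equiv\vartheta^2$, then $\tan J=\vartheta r$ and $\gamma=\sin^2J$, and that line equals
$$|\nabla\log W|^2_{\hat g}+\vartheta^2\big(W^{-2}r^2|\mathrm{II}|^2+2W^{-4}|\nabla^\Sigma r|^2+W^{-6}(r')^2\big).$$
Since $|\nabla^2w|^2=r^2|\mathrm{II}|^2+2|\nabla^\Sigma r|^2+(r')^2$, the stated inequalities hold on $\{r>0\}$. They extend to its closure by continuity, and they are trivial where $w$ is locally constant. ∎

*Proof of Lemma 2.2(2).* We use the continuity method, scaling $F$ to zero. The equation is elliptic, and its linearization is invertible because $\beta'\ge\tau$. The maximum principle gives $\min F\le w\le\max F$.

At an extremum of $w-F$ the two gradients agree. Hence $|\beta(w-F)|\le\sup|\operatorname{div}X_F|$, where $X_F$ is the field associated with $F$. So $w-F$ stays in a compact subinterval of the domain of $\beta$.

The field $\nabla_XX$ is a nonnegative symmetric tensor applied to $\nabla r$. At a positive maximum of $r$, its divergence is therefore nonpositive. There $\nabla X$ is symmetric, so (A.1) gives
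$$\beta'\,|X|\,(r-|\nabla F|)\le X(\operatorname{div}X)\le|X|^2\sup|\mathrm{Ric}_m| .$$
This bounds $r$. The $C^{1,\alpha}$ and Schauder estimates [3, Chapters 13 and 6] close the argument. ∎

## Appendix B. Removing the Euclidean factor

**Lemma B.1.** *Suppose that $M^n$ is closed, $N\ge n\ge5$, $0<\delta<\frac14$, and $w\colon M\to\mathbb R^N$ is continuous. Suppose that $(w,y)\colon M\times\mathbb D^k\to\mathbb R^N\times\mathbb R^k$ is within Euclidean distance $\delta/2$ of a continuous map with image in finitely many affine simplices of dimension at most $n+k-2$. Then there is a continuous map $w'$ from $M$ to the $(n-2)$-skeleton of the cubical lattice $\delta\mathbb Z^N$ with $\|w'-w\|\le5\delta$.*

*Proof.* Let $\mathcal Z$ be the dual $(N-n+1)$-skeleton. Its complement deformation retracts to the $(n-2)$-skeleton, preserving each cube. So for a lattice box $Q$, the space $Y_Q=Q\setminus\mathcal Z$ is $(n-3)$-connected.

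Since $(N-n+1)+(n+k-2)<N+k$, a small translation makes the approximating map miss $\mathcal Z\times\{0\}$. Interpolate with $(w,y)$ over $\frac12\le|y|\le1$. The resulting map $\Psi$ still misses $\mathcal Z\times\{0\}$, is within $\delta$ of $(w,y)$, and equals $(w,y)$ on $M\times\partial\mathbb D^k$.

Let $E_Q$ be the space of maps
$$\mathbb D^k\to(Q\times\mathbb R^k)\setminus(\mathcal Z\times\{0\})$$
whose second component is the inclusion on $\partial\mathbb D^k$. Embed $Y_Q$ in $E_Q$ by $a\mapsto(y\mapsto(a,y))$.

The target of these maps is homotopy equivalent to $(Y_Q\times\mathbb D^k)\cup(Q\times\mathbb S^{k-1})$. Collapsing the contractible subspace $(\{a_0\}\times\mathbb D^k)\cup(Q\times\mathbb S^{k-1})$, for a base point $a_0\in Y_Q$, gives $\Sigma^kY_Q$. The space of allowed boundary values is also contractible. So the inclusion $Y_Q\to E_Q$ is, up to weak equivalence, the suspension map $Y_Q\to\Omega^k\Sigma^kY_Q$. By Freudenthal's theorem [7, Corollary 4.24], the pair $(E_Q,Y_Q)$ is $(2n-5)$-connected, and $2n-5\ge n$.

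Triangulate $M$ so that $w$ oscillates by at most $\delta$ on each simplex $\tau$. Let $Q(\tau)$ be the smallest lattice box containing the $\delta$-neighborhood of $w(\tau)$. These boxes increase with $\tau$ and have sides at most $5\delta$.

The map $x\mapsto\Psi(x,\cdot)$ sends $\tau$ into $E_{Q(\tau)}$. By the connectivity just proved, we can deform it skeleton by skeleton, respecting these inclusions, until it sends each $\tau$ into $Y_{Q(\tau)}$. Composing with the retraction gives $w'$. ∎
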